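# Hahn's rainbow path conjecture for large $n$: the only exception

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $n$, every properly edge-coloured $K_n$ has a rainbow Hamilton path, unless $n$ is a power of two and the colouring is the one found by Maamoun and Meyniel in 1984. This determines exactly when a 1980 conjecture of Hahn holds for large $n$. It sharpens the theorem of Bowtell, Montgomery, Müyesser and Pokrovskiy that there is always a rainbow path on $n-1$ vertices. We also find a rainbow cycle of length at least $n-3$, which is within one of optimal. Finally, we characterise the large Latin squares with no rainbow directed Hamilton path, and deduce the Latin square case of a conjecture of Gould and Kelly for large $n$.

## 1 Introduction

An edge-colouring is *proper* if edges sharing a vertex have different colours, and a subgraph is *rainbow* if all its edges have different colours. Hahn [11] conjectured in 1980 that every properly coloured $K_n$ has a rainbow Hamilton path. Maamoun and Meyniel [13] refuted this by taking the vertex set $\mathbb F_2^k$, $k\ge2$, and giving $xy$ the colour $x+y$. A rainbow Hamilton path would use every nonzero vector, so its colours would sum to zero. But they also sum to the sum of its two distinct ends.

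Andersen [4] then conjectured that there is always a rainbow path on $n-1$ vertices. Alon, Pokrovskiy and Sudakov [2] proved this asymptotically, and Balogh and Molla [5] improved their error term. Recently, Bowtell, Montgomery, Müyesser and Pokrovskiy [6] proved Andersen's conjecture for large $n$. They also found a rainbow Hamilton path whenever at least $n$ colours are used.

This leaves Hahn's question open for colourings with $n-1$ colours, that is, for the 1-factorisations of $K_n$, where the path must use every colour. Gould, Kelly, Kühn and Osthus [9] showed that almost all of these have a rainbow Hamilton path. We show that, for large $n$, the known counterexample is the only one.

**Theorem 1.1.** *For all sufficiently large $n$, a properly coloured $K_n$ has a rainbow Hamilton path if and only if it is not, up to relabelling vertices and colours, a Maamoun–Meyniel colouring.*

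In particular, Hahn's conjecture is true for every large $n$ that is not a power of two.

It was also shown in [6] that, for large $n$, there is always a rainbow cycle missing at most $101$ vertices. We reduce this number to three.

**Theorem 1.2.** *For all sufficiently large $n$, every properly coloured $K_n$ has a rainbow cycle of length at least $n-3$.*

The bound cannot be raised above $n-2$. Indeed, delete two vertices from a Maamoun–Meyniel colouring, leaving $n$ vertices and $n+1$ colours. The colours omitted by a rainbow cycle sum to zero, so there are at least three of them. Akbari, Etesami, Mahini and Mahmoody [1] conjectured the bound $n-2$ for colourings with the minimum number of colours. We fall one short of that conjecture.

### 1.1 The Gould–Kelly conjecture on connected transversals

Let $\overleftrightarrow{K_n}$ be the complete digraph on $n$ vertices with a loop at each vertex. A Latin square of order $n$ gives an *optimal colouring* of $\overleftrightarrow{K_n}$, in which the edge from $x$ to $y$ receives the symbol in cell $(x,y)$. For large $n$, every such colouring has a rainbow directed path on $n-1$ vertices [6], which settles a conjecture of Gyárfás and Sárközy [10] for these $n$.

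We determine when the last vertex can be included. The *difference colouring* of an abelian group gives the edge from $x$ to $y$ the colour $y-x$.

**Theorem 1.3.** *For all sufficiently large $n$, an optimally coloured $\overleftrightarrow{K_n}$ has a rainbow directed Hamilton path if and only if it is not, up to relabelling vertices and colours, the difference colouring of an abelian group whose elements sum to zero.*

For the colouring $x^{-1}y$ of a non-abelian group, this recovers the theorem of Müyesser and Pokrovskiy [16] that large non-abelian groups are sequenceable.

Gould and Kelly [8] conjectured that every properly coloured $\overleftrightarrow{K_n}$ has a rainbow directed path or cycle with at least $n-1$ edges. For Latin squares, this asks for a *connected* transversal with $n-1$ cells. We confirm this case for large $n$.

**Corollary 1.4.** *For all sufficiently large $n$, every optimally coloured $\overleftrightarrow{K_n}$ has a rainbow directed path or cycle with $n-1$ edges.*

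### 1.2 Proof methods

We use as a black box the result from [6] that $100$ spare colours force a rainbow Hamilton cycle in a typical digraph. That result rests on Montgomery's work [14] on the Ryser–Brualdi–Stein conjecture. We then build a small structure which absorbs the spare colours.

Several ideas come from [14]: switching between edges of the same colour, absorbing colours along an alternating path, and exchanging two colours using a pair of 4-cycles. So does the observation that abelian groups are what obstruct such exchanges. Absorbers for pairs also appear in [16]. To turn matchings into paths we use the Hamilton routers of [6].

There are three new ingredients. First, we construct robust switchers by a short adaptation of Janzer's count of degenerate closed walks [12]. Second, we design an absorber in which a single choice between two colours prevents the final path from closing up. Third, we show that this choice is available in every complete digraph properly coloured with $n-1$ colours, unless the colouring comes *exactly* from an abelian group.

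**Organisation of the paper.** Section 2 contains an overview and the results we quote. Sections 3 and 4 construct the switchers and the absorber. Section 5 proves our main technical result, Theorem 5.1, and Section 6 deduces the results above.

## 2 Preliminaries and proof overview

### 2.1 Notation

Apart from $\overleftrightarrow{K_n}$, digraphs have no loops. Paths and cycles in digraphs are directed, and $c(xy)$ is the colour of the edge from $x$ to $y$. A digraph is properly coloured if edges with a common tail or a common head have different colours. We regard a coloured graph as a digraph by taking both orientations of each edge. Throughout, $n$ is sufficiently large, and asymptotic estimates are uniform over the digraphs considered.

**Definition 2.1** ([6]). A properly coloured digraph is *$(n,\varepsilon)$-typical* if its number of vertices, all its in- and out-degrees, and the sizes of all its colour classes lie between $(1-\varepsilon)n$ and $(1+\varepsilon)n$.

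Counting edges shows that such a digraph has $(1+O(\varepsilon))n$ colours.

### 2.2 Overview

Suppose that a rainbow structure covers everything outside an absorber but leaves a set $S$ of $100$ colours unused. Our absorber contains families of same-coloured edges, and can release the two ends of any one edge in each family. We look for a path which alternates between released edges and edges with colours in $S$. Using the latter edges absorbs $S$, and leaves two loose ends which become the ends of the Hamilton path.

The difficulty is that the alternating walk may repeat a vertex. We insert random auxiliary colours to make every repetition unlikely, except for one between the two ends. That repetition is a real obstruction, as the Maamoun–Meyniel colouring shows. However, suppose one step of the walk may use either of two colours $d,d'$. The two walks from a given start then finish at different vertices, so at most one of them closes up. It therefore suffices to find one gadget elsewhere which can use whichever of $d,d'$ is left.

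### 2.3 Results for typical digraphs

**Theorem 2.2** ([6, Theorem 4.1(3)]). *There is a constant $K_0\ge1$ such that, for large $n$, every $(n,\log^{-K_0}n)$-typical digraph with exactly $n$ vertices and at least $n+100$ colours has a rainbow Hamilton cycle.*

A *comparator* consists of $20$ vertices, including two inputs and two outputs, and $18$ colours, with the following property. For either bijection from the inputs to the outputs, there are two disjoint paths realising it which together cover the $20$ vertices and use each of the $18$ colours once.

**Lemma 2.3** ([6, Lemmas 3.3 and 3.5]). *Let $D$ be $(n,1/\log n)$-typical, and let $J$ be a set of at most $n/10^{10}$ vertices and colours. Then $D$ has a comparator avoiding $J$. Also, for any distinct vertices $x,y$, it has a rainbow $x,y$-path of length three whose colours and internal vertices avoid $J$.*

By a theorem of Montgomery, Pokrovskiy and Sudakov [15, Theorem 1.10], a properly coloured $K_n$ with no rainbow Hamilton cycle has more than $(1-\varepsilon)n$ colours with more than $(1-\varepsilon)n/2$ edges each. Here $\varepsilon$ may be any fixed negative power of $\log n$. Combining this with [6, Lemma 5.3] gives the following.

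**Lemma 2.4** ([6, 15]). *Fix $K>0$. Let $G$ be a properly coloured $K_n$ with at least $n$ colours and no rainbow Hamilton cycle. Then there are distinct vertices $x,y$, a rainbow $x,y$-path $P$, and a spanning subgraph $H$ of $G-(V(P)\setminus\{x,y\})$, such that $H$ is $(n,\log^{-K}n)$-typical, shares no colour with $P$, and has at least $|V(H)|-1$ colours.*

### 2.4 Linking and contraction

The next lemma is a form of the Hamilton router construction in [6]. We include the proof because we need it at a different scale.

**Lemma 2.5.** *Let $D$ be $(n,1/\log n)$-typical. Let $X,Y$ be disjoint sets of $r\ge1$ vertices and let $J$ be a set of colours, where $r,|J|\le n^{0.999}$. Then there are a set $U\supseteq X\cup Y$ of $28r+4$ vertices, distinct $u,v\in U$, and a set $C_U$ of $|U|-r-1$ colours outside $J$, with the following property.*

*For every bijection $\phi:X\to Y$, there is a $u,v$-path with vertex set $U$ consisting of the $r$ edges $x\phi(x)$, which need not lie in $D$, and one edge of $D$ of each colour in $C_U$.*

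*Proof.* Write $X=\{x_1,\dots,x_r\}$ and $Y=\{y_1,\dots,y_r\}$, and choose two new vertices $u=y_0$ and $v=x_0$. Using Lemma 2.3, choose comparators $R_1,\dots,R_r$. For each $0\le i\le r$, form a route from $y_i$ to $x_i$ as follows. It passes from the second input of $R_i$ to its second output, and then from the first input of $R_{i+1}$ to its first output, where $R_0$ and $R_{r+1}$ are skipped. Make the $3r+1$ required connections by paths of length three.

By Lemma 2.3, each choice can use new vertices and new colours outside $J$. Let $U$ and $C_U$ be the sets of vertices and colours used. Then $|U|=28r+4$ and $|C_U|=27r+3$.

Given $\phi$, add the edges $x\phi(x)$ and $vu$ to the routes. This gives disjoint cycles covering $U$. For $i=1,\dots,r$ in turn, if the two paths through $R_i$ lie on different cycles, replace them by the other two paths through $R_i$. This merges those cycles.

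At the end, each comparator lies within one cycle. Consecutive comparators are joined by a connecting path, and every cycle meets a comparator, so there is only one cycle. Delete $vu$ from it. $\square$

Given distinct $u,v\in U\subseteq V(D)$ and a set $C'$ of colours, we *contract $(U,u,v,C')$* as follows. Replace $U$ by one new vertex, which inherits the edges from $V(D)\setminus U$ to $u$ and the edges from $v$ to $V(D)\setminus U$. Then delete all edges with colours in $C'$.

The resulting digraph $D'$ is properly coloured. Each degree falls by at most $|U|+|C'|$, and each colour outside $C'$ loses at most $2|U|$ edges. Thus, if $D$ is $(n,\varepsilon)$-typical with $\varepsilon=o(1)$, and $|U|+|C'|=O(n^{0.999})$, then $D'$ is $(n,\varepsilon+O(n^{-0.001}))$-typical and retains every colour outside $C'$. The same holds after deleting three further vertices. In any path or cycle of $D'$, the new vertex can be replaced by a $u,v$-path with vertex set $U$.

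## 3 Switchers in typical coloured digraphs

In this section and the next, $D$ is an $(n,1/\log n)$-typical digraph with vertex set $V$ and colour set $C$. Take two copies $V^+,V^-$ of $V$. The members of $V^+\cup V^-\cup C$ are *points*, of three *types*. Each edge $xy$ gives a *triple* $\{x^+,y^-,c(xy)\}$. A *perfect matching* of a set of points is a partition of it into triples.

The members of $V\cup C$ are *elements*. Each point $p$ has an underlying element $\pi(p)$, given by $\pi(x^\pm)=x$ for $x\in V$ and $\pi(a)=a$ for $a\in C$. A set or list of points is *clean* if their underlying elements are distinct. We use the following facts repeatedly.

- **A1** There are $(1+o(1))n$ points of each type, and each point is in $(1+o(1))n$ triples.
- **A2** Any two points are in at most one triple.
- **A3** Every triple is clean.

For a point $z$, a *$z$-pair* is a pair of points forming a triple with $z$. Set
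$$\ell=4000,\qquad s=n^{0.999}.$$

**Definition 3.1.** Let $e,f$ be $z$-pairs. An *$e,f$-switcher* is a set $I$ of at most $6\ell$ points such that $I,e,f$ are disjoint, their union is clean, and both $I\cup e$ and $I\cup f$ have perfect matchings. We call $(e,f)$ *robust* if, for every set $B$ of at most $s$ elements, some $e,f$-switcher $I$ satisfies $\pi(I)\cap B=\emptyset$.

We find switchers as cycles in a graph on pairs, much as comparators are found in [6]. The counting argument is Janzer's [12]. The additional idea is to count a cycle as degenerate when it meets a set witnessing that one of its edges is not robust.

**Lemma 3.2.** *There are $O(n^{3-1/4000})$ choices of a point $z$ and $z$-pairs $e,f$ such that $(e,f)$ is not robust.*

*Proof.* Given $z$ and $e$, only $O(1)$ choices of $f$ share an underlying element with $e$. We therefore need only count the choices whose five points are clean.

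Fix the type of $z$, and let $A_1,A_2$ be the other two types. Define a bipartite graph $\Gamma$ on $A_1^2\cup A_2^2$ as follows. Join $(p,p')$ to $(q,q')$ if $e=\{p,q\}$ and $f=\{p',q'\}$ are $z$-pairs for some $z$, these five points are clean, and $(e,f)$ is not robust. Call $z$ the *label* of this edge. The graph has $\nu\le3n^2$ vertices and maximum degree at most $2n$. It suffices to show that its average degree $\bar d$ is $O(n^{1-1/4000})$.

For each edge $g$ of $\Gamma$, with corresponding pairs $e,f$, fix a set $B(g)$ of at most $2s$ elements which meets $\pi(I)$ for every $e,f$-switcher $I$ and contains the five elements underlying $g$.

Consider a closed walk of length $2\ell$ in $\Gamma$. Choose one of its $2\ell$ steps and one of the two directions around the walk. Say that this step goes from $\alpha$ to $\beta$, and let $Q$ consist of the preceding $\ell$ steps. Call the choice a *clash* if the label of $\alpha\beta$, or a coordinate of $\beta$, has its underlying element in $\bigcup_{g\in Q}B(g)$.

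**Claim 1.** *Every closed walk of length $2\ell$ has a clash.*

*Proof.* Suppose some walk has none. Write its vertices as $(p_i,p_i')$, with indices modulo $2\ell$, and let $z_i$ label the step from position $i-1$ to position $i$.

Start from any step $g$ and move at most $\ell$ steps away in either direction. In this way we reach every other step and every vertex position not on $g$. Hence all points in these other positions have their underlying elements outside $B(g)$. As this holds for every $g$, the list of all $6\ell$ points $p_i,p_i',z_i$ is clean.

Let $T_i=\{p_{i-1},p_i,z_i\}$ and $T_i'=\{p'_{i-1},p'_i,z_i\}$. Both
$$\{T_i:i\text{ odd}\}\cup\{T_i':i\text{ even}\}\quad\text{and}\quad\{T_i':i\text{ odd}\}\cup\{T_i:i\text{ even}\}$$
are perfect matchings of the $6\ell$ points. Delete $T_1$ from the first and $T_1'$ from the second. This shows that the points outside $T_1\cup T_1'$ form a $\{p_0,p_1\},\{p_0',p_1'\}$-switcher. Its underlying elements avoid $B(g)$ for the first step $g$, a contradiction. $\boxdot$

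Let $W_r(\alpha,\gamma)$ count the walks of length $r$ from $\alpha$ to $\gamma$. Then $\Lambda_r=\sum_{\alpha,\gamma}W_r(\alpha,\gamma)^2$ counts the closed walks of length $2r$. The number of closed walks of length $2\ell$ with a clash at a specified step and direction is
$$\Xi=\sum_{(Q,\beta)}W_{\ell-1}(\beta,\gamma).$$
Here $Q$ ranges over all walks of length $\ell$, with first vertex denoted $\gamma$ and last vertex $\alpha$, and $\beta$ ranges over the neighbours of $\alpha$ which clash with $Q$.

By **A2**, an edge $\alpha\beta$ is determined by $\alpha$ together with its label or either coordinate of $\beta$. Each $Q$ therefore admits at most $3\cdot2s\ell$ choices of $\beta$. The Cauchy–Schwarz inequality gives
$$\Xi^2\le\Bigg(\sum_{(Q,\beta)}W_\ell(\alpha,\gamma)\Bigg)\Bigg(\sum_{(Q,\beta)}\frac{W_{\ell-1}(\beta,\gamma)^2}{W_\ell(\alpha,\gamma)}\Bigg)\le 6s\ell\Lambda_\ell\cdot2n\Lambda_{\ell-1}.$$
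For the second factor, we used that there are $W_\ell(\alpha,\gamma)$ walks $Q$ with given ends, and at most $2n$ choices of $\alpha$ for each $\beta$.

By Claim 1, $\Lambda_\ell\le4\ell\,\Xi$, so $\Lambda_\ell\le192\ell^3sn\Lambda_{\ell-1}$. Now $\Lambda_r$ is the sum of the $2r$th powers of the eigenvalues of $\Gamma$. Hence $\Lambda_\ell\ge\bar d^{\,2\ell}$, and Hölder's inequality gives $\Lambda_{\ell-1}\le\nu^{1/\ell}\Lambda_\ell^{1-1/\ell}$. Therefore
$$\bar d^{\,2}\le\Lambda_\ell^{1/\ell}\le192\ell^3sn\,\nu^{1/\ell}=O(n^{2-1/2000}).\qquad\square$$

Call a $z$-pair $e$ *good* if $(e,f)$ is robust for at least $2n/3$ of the $z$-pairs $f$. Call a point $z$ *good* if all but at most $n/\log n$ of the $z$-pairs are good. By **A1**, a pair which is not good has at least $n/4$ non-robust partners. Lemma 3.2 therefore shows that all but $o(n)$ points are good.

Chaining switchers gives a structure which can release any one pair from a family.

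**Lemma 3.3.** *Let $\mathcal F$ be a nonempty family of good $z$-pairs whose union is clean. Let $B$ be a set of elements with $|B|+13\ell|\mathcal F|\le s$. Then there is a clean set $Z\supseteq\bigcup\mathcal F$ of at most $13\ell|\mathcal F|$ points such that $\pi(Z\setminus\bigcup\mathcal F)$ avoids $B$, and $Z\setminus e$ has a perfect matching for each $e\in\mathcal F$.*

*Proof.* List $\mathcal F$ in any order. Any two good $z$-pairs have at least $n/4$ common robust partners, and each element underlies a point of at most two $z$-pairs. We can therefore insert a common robust partner between each two consecutive members of the list, always using new elements outside $B$.

Next, use robustness to choose a switcher for each two consecutive pairs of the extended list, again using new elements outside $B$. Let $Z$ be the union of all the pairs and switchers. It has at most $(4+12\ell)|\mathcal F|$ points, so at most $s$ elements are forbidden at any stage.

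To match $Z\setminus e$, match each switcher before $e$ together with the pair preceding it, and each switcher after $e$ together with the pair following it. $\square$

## 4 Absorbing the spare colours

The absorber has two versions. Version (a) leaves the two ends of a path uncovered, while version (b) leaves two colours unused.

**Lemma 4.1.** *Let $d,d'$ be distinct colours, and fix one of the conditions*

*(a) $p\in V^+$ and $p'\in V^-$;  (b) $p,p'\in C$.*

*There is a clean set $Z$ of $O(n^{0.998})$ points, containing neither $d$ nor $d'$, with the following property. For every set $S$ of $100$ colours outside $Z\cup\{d,d'\}$, there are $d^*\in\{d,d'\}$ and distinct $p,p'\in Z$ satisfying the chosen condition such that $(Z\setminus\{p,p'\})\cup S\cup\{d^*\}$ has a perfect matching.*

*Proof.* Let $k=101$ and $L=10^6$. We use words $w=w_1\cdots w_{409}$, whose letters are points, of the form
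$$w=(h_1s_1)(h_2s_2)\cdots(h_ks_k)\;h_{k+1}h_{k+2}\;(t_1h_1)(t_2h_2)\cdots(t_{k+1}h_{k+1})\;h_{k+2}.\tag{1}$$
Each $s_i$ occurs in an even position and each $t_i$ in an odd position. Each $h_i$ occurs once in an odd position and once in an even position.

In version (a), all letters are colours. In version (b), we take $h_1,h_{k+2},t_1\in V^-$ and $t_2\in V^+$, and all other letters are colours.

A *$w$-walk* is a sequence of points $p_0,\dots,p_{409}$ such that every $\{p_{j-1},w_j,p_j\}$ is a triple, where $p_0\in V^+$ in version (a) and $p_0\in C$ in version (b). The types of its points are determined, and are consistent with those of the letters. In version (a) they alternate between $V^+$ and $V^-$, ending in $V^-$. In version (b) they are
$$C,\ \underbrace{V^+,V^-,\dots,V^+}_{p_1,\dots,p_{2k+1}},\ C,\ V^+,\ C,\ \underbrace{V^-,V^+,\dots,V^+}_{p_{2k+5},\dots,p_{4k+4}},\ C.$$
Thus $p_0,p_{409}$ satisfy the chosen condition.

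By **A2**, a $w$-walk is determined by its point in any one position. By **A1**, only $o(n)$ starting points are lost at each step. Hence there are $(1+o(1))n$ $w$-walks.

Fix good points $t_1,\dots,t_{k+1}$ of the required types. For each $i\le k+2$, fix a set $P_i$ of $L$ good points of the type required for $h_i$. Choose all these points with distinct underlying elements, different from $d$ and $d'$. Let $T$ be the set of all of them, so $|T|=O(1)$.

For each set $S$ of $100$ colours, fix an ordering $s_1,\dots,s_{100}$. An *$S$-word* is a word (1) with these letters, with $s_{101}\in\{d,d'\}$, and with $h_i\in P_i$ for each $i$. Call a $w$-walk *suitable* if it is clean, its underlying elements avoid $\pi(T)\cup\{d,d'\}$, and $\{p_{j-1},p_j\}$ is a good $w_j$-pair for each odd $j$.

**Claim 2.** *For every $S$, some $S$-word $w$ has at least $n/4$ suitable $w$-walks.*

*Proof.* Choose the variables $h_1,\dots,h_{k+2},s_{101}$ independently and uniformly from their ranges. The letters in odd positions are good points, so only $o(n)$ walks fail the last two conditions. It remains to count the walks with $\pi(p_i)=\pi(p_j)$ for some $i<j$. By **A3**, we may assume $j\ge i+2$.

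Suppose that a variable with $R$ possible values occurs exactly once in the segment $w_{i+1}\cdots w_j$. Condition on the other variables, and fix $p_i$. The equation $\pi(p_i)=\pi(p_j)$ determines $p_j$, since its type is known. Working forwards from $p_i$ and backwards from $p_j$ determines the points on either side of the variable. By **A2**, at most one value of the variable forms a triple with them. Summing over $p_i$, the expected number of walks with $\pi(p_i)=\pi(p_j)$ is at most $(1+o(1))n/R$.

If the segment is the whole word, we apply this to $s_{101}$, with $R=2$.

Now suppose it is not. The word begins and ends with an $h$-letter, and among any two consecutive letters there is an $h$-letter. The $h$-letters of the segment therefore form a nonempty proper interval of
$$h_1\cdots h_{k+2}\,h_1\cdots h_{k+2}.$$
If this interval has length at most $k+2$, its entries are distinct. Otherwise the entries outside it are distinct, and each of them occurs exactly once inside it. In either case we can take $R=L$.

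The expected number of suitable walks is thus at least
$$\Big(1-\frac12-\binom{410}{2}\frac1L-o(1)\Big)n\ge\frac n4.\qquad\boxdot$$

For a given word, each element underlies a point of at most $410$ walks. So, for each $S$, we can greedily select at least $n/(4\cdot410^2)\ge n/10^6$ of the walks from Claim 2, no two of which share an underlying element.

We next choose the pairs which the absorber will be able to release. Let $q=n^{-0.002}$. Independently give each element outside $\pi(T)\cup\{d,d'\}$ at most one *mark*. The marks are the pairs $(z,A)$, where $z\in T$ and $A$ is a type, and each is given with probability $q$. For $z\in T$, let $\mathcal F_z$ consist of the good $z$-pairs $e$ such that, for both $p\in e$, the element $\pi(p)$ has the mark $(z,\text{type of }p)$. By **A2**, the pairs in all these families are disjoint and their union is clean.

With probability $1-o(1)$, the following all hold.

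- **B1** $\sum_{z\in T}|\mathcal F_z|=O(n^{0.998})$.
- **B2** Every $\mathcal F_z$ is nonempty.
- **B3** For every $S$, there are an $S$-word $w$ and a suitable $w$-walk with $\{p_{j-1},p_j\}\in\mathcal F_{w_j}$ for every odd $j$.

Indeed, **B1** follows from Chernoff's bound for the number of marked elements. For **B2**, each $z\in T$ has $\Omega(n)$ good pairs with no underlying element in common, and these enter $\mathcal F_z$ independently with probability $q^2$. For **B3**, the walks selected for $S$ succeed independently, each with probability $q^{410}=n^{-0.82}$. They all fail with probability at most $\exp(-n^{0.18}/10^6)$, and there are at most $(2n)^{100}$ sets $S$.

Fix such an outcome. Apply Lemma 3.3 to each $\mathcal F_z$ in turn, obtaining a set $Z_z$. Each time, forbid $d$, $d'$, and the elements underlying $T$, the families, and the earlier sets. This is possible as $n^{0.998}=o(s)$. Then
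$$Z=\bigcup_{z\in T}Z_z\ \cup\ P_1\cup\dots\cup P_{k+2}$$
is a clean disjoint union of size $O(n^{0.998})$ which avoids $d,d'$.

Given $S$ as in the lemma, take the word and walk from **B3**, and set $d^*=s_{101}$. Take the following triples.

1. For each odd $j$, a perfect matching of $Z_{w_j}\setminus\{p_{j-1},p_j\}$.
2. For each even $j$, the triple $\{p_{j-1},w_j,p_j\}$.
3. For each $i$ and each $z\in P_i\setminus\{h_i\}$, the triple $e\cup\{z\}$ for some $e\in\mathcal F_z$, together with a perfect matching of $Z_z\setminus e$.

The odd positions of $w$ list each $t_i$ and each $h_i$ once. The even positions list each $h_i$ and each member of $S\cup\{d^*\}$ once. These triples therefore partition $(Z\setminus\{p_0,p_{409}\})\cup S\cup\{d^*\}$. $\square$

## 5 Hamilton paths and cycles in typical digraphs

We now combine the absorber with Theorem 2.2. From here on, let $K=K_0+1$.

**Theorem 5.1.** *Let $D$ be an $(n,\log^{-K}n)$-typical digraph with $N$ vertices and $m$ colours, and let $d,d'$ be distinct colours of $D$.*

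*(a) If $m\ge N$, then $D$ has a rainbow Hamilton path using at most one of $d,d'$.*

*(b) If $m\ge N+3$, then $D$ has a rainbow Hamilton cycle using at most one of $d,d'$.*

Part (b) replaces the constant $100$ in Theorem 2.2 by $3$, and this is optimal. A Maamoun–Meyniel colouring with three vertices deleted has $N+2$ colours, and a rainbow Hamilton cycle in it would omit two distinct vectors with sum zero.

*Proof.* Take $Z$ from the corresponding version of Lemma 4.1. Put
$$X=\{x:x^+\in Z\},\qquad Y=\{y:y^-\in Z\},\qquad C_Z=Z\cap C.$$
As $Z$ is clean, $X$ and $Y$ are disjoint. Count the points of each type in any perfect matching given by Lemma 4.1. This shows that $|X|=|Y|=r$, say, where
$$|C_Z|+101=r-1\ \text{ in (a)},\qquad |C_Z|+99=r\ \text{ in (b)}.\tag{2}$$

Apply Lemma 2.5 to $X,Y$ with $J=C_Z\cup\{d,d'\}$, and contract $(U,u,v,C_U\cup J)$. The resulting digraph $D'$ has $N'=N-|U|+1$ vertices. Its number of colours is
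$$m-(|U|-r-1)-|C_Z|-2=N'+(m-N)+r-|C_Z|-2,$$
which is at least $N'+100$ in both cases, by (2). Moreover, $D'$ is $(n,2\log^{-K}n)$-typical, and hence $(N',\log^{-K_0}N')$-typical. By Theorem 2.2, it has a rainbow Hamilton cycle $F$.

Let $S$ be a set of $100$ colours of $D'$ not used on $F$. Lemma 4.1 gives $d^*\in\{d,d'\}$ and a rainbow matching $M$ from $X$ to $Y$ with colours in $C_Z\cup S\cup\{d^*\}$. In (b), $M$ is perfect. In (a), it misses exactly one $x\in X$ and one $y\in Y$, and we complete it by an uncoloured edge $xy$.

By Lemma 2.5, this perfect matching extends to a $u,v$-path on $U$ whose other edges use the colours of $C_U$. Substitute this path for the contracted vertex of $F$. We obtain a cycle through all the vertices of $D$ which repeats no colour and uses at most one of $d,d'$. This proves (b), and deleting $xy$ proves (a). $\square$

## 6 The conjectures of Hahn and Gould–Kelly for large $n$

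### 6.1 Colour switchers

In this subsection, $D$ is a complete loopless digraph on $n$ vertices, properly coloured with $n-1$ colours. Each colour $a$ then defines a permutation $\sigma_a$ without fixed points, which sends the tail of each $a$-coloured edge to its head.

A *quadrangle* consists of four distinct vertices $x,x',y,y'$ and the four edges from its *tails* $x,x'$ to its *heads* $y,y'$. It is the union of two matchings. Following [14], a *colour switcher* is a pair of vertex-disjoint rainbow quadrangles whose matchings have the colour sets
$$\{a_1,a_3\},\ \{a_2,d\}\qquad\text{and}\qquad\{a_1,a_3\},\ \{a_2,d'\},$$
respectively, where $d\ne d'$.

**Lemma 6.1.** *If $D$ has a colour switcher, then it has a rainbow Hamilton path and a rainbow cycle of length $n-3$.*

*Proof.* Let $X$ be the four tails and $Y$ the four heads. Taking one matching from each quadrangle gives perfect matchings $M,M'$ from $X$ to $Y$, with colour sets $\{a_1,a_2,a_3,d\}$ and $\{a_1,a_2,a_3,d'\}$.

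Apply Lemma 2.5 with $J=\{a_1,a_2,a_3,d,d'\}$, and contract $(U,u,v,C_U\cup\{a_1,a_2,a_3\})$. The result is $(n,\log^{-K}n)$-typical. It has $N=n-|U|+1$ vertices and
$$(n-1)-(|U|-5)-3=N$$
colours, including $d$ and $d'$. By Theorem 5.1(a), it has a rainbow Hamilton path omitting $d$ or $d'$. Replace the contracted vertex by the path on $U$ through $M$ in the first case, and through $M'$ in the second. This gives a rainbow Hamilton path of $D$.

For the cycle, delete three vertices other than the contracted one, and use Theorem 5.1(b) instead. $\square$

The next lemma is a relative of the classical quadrangle criterion for group tables. Since a colour switcher must consist of disjoint rainbow quadrangles, we need a way to move degenerate configurations into general position.

**Lemma 6.2.** *If $D$ has no colour switcher, then it is the loopless part of the difference colouring of an abelian group.*

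*Proof.* Call an event *likely* if it has probability $1-O(1/n)$. We use the following observation. Suppose that $x,y,x',y'$ are independent random vertices, that $x\ne y$ is likely, and that each of $x',y'$ takes any given value with probability $O(1/n)$. Then these vertices likely form a rainbow quadrangle. Indeed, once $x,y,x'$ are distinct, at most five values of $y'$ fail.

For an edge $e=xy$ and colours $g,h$, let $F_e(g,h)$ be the colour of the edge from $\sigma_h^{-1}y$ to $\sigma_gx$, when these vertices differ. Choose $g,h$ independently and uniformly. The tails $x,\sigma_h^{-1}y$ and heads $y,\sigma_gx$ likely form a rainbow quadrangle, whose matchings have the colour sets $\{g,h\}$ and $\{c(e),F_e(g,h)\}$.

If $e,f$ are vertex-disjoint edges, then their two quadrangles are likely vertex-disjoint. Indeed, corresponding vertices always differ, and any other two vertices agree with probability $O(1/n)$. As there is no colour switcher, we obtain
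$$c(e)=c(f)\quad\Longrightarrow\quad F_e(g,h)=F_f(g,h)\text{ is likely}.\tag{3}$$
This also holds when $e$ and $f$ intersect, by comparing each with a third edge of their colour which is disjoint from both.

**Claim 3.** *For any colours $a_1,\dots,a_4$, not necessarily distinct, the permutation $\sigma_{a_4}^{-1}\sigma_{a_3}\sigma_{a_2}^{-1}\sigma_{a_1}$ is the identity or has no fixed point.*

*Proof.* Suppose it fixes $v_0$ but not $v_0'$. Define
$$v_1=\sigma_{a_1}v_0,\quad v_2=\sigma_{a_2}^{-1}v_1,\quad v_3=\sigma_{a_3}v_2,\quad v_4=\sigma_{a_4}^{-1}v_3,$$
and define $v_1',\dots,v_4'$ in the same way. Then $v_4=v_0$, $v_4'\ne v_0'$, and $v_i\ne v_i'$ for all $i$.

Choose colours $g_0,\dots,g_3$ independently and uniformly, and put $g_4=g_0$. Let $u_i=\sigma_{g_i}v_i$ for even $i$ and $u_i=\sigma_{g_i}^{-1}v_i$ for odd $i$. Define $u_i'$ from $v_i'$ in the same way. Then $u_4=u_0$, $u_4'\ne u_0'$, and $u_i\ne u_i'$ for all $i$.

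It is likely that the tails $u_1,u_3$ and heads $u_0,u_2$ form a rainbow quadrangle, that their primed versions do too, and that the two quadrangles are disjoint. By (3), it is also likely that
$$c(u_1u_0)=c(u_1'u_0'),\quad c(u_1u_2)=c(u_1'u_2'),\quad c(u_3u_2)=c(u_3'u_2'),\quad c(u_3u_0)=c(u_3'u_4').$$
Since $u_4'\ne u_0'$, the last equation gives $c(u_3u_0)\ne c(u_3'u_0')$. The two quadrangles then form a colour switcher, a contradiction. $\boxdot$

Let $\Sigma$ consist of the identity and the permutations $\sigma_a$. For any vertices $x,y$, exactly one member of $\Sigma$ sends $x$ to $y$. We show that $\Sigma$ is a group.

First, $\rho=\sigma_g\sigma_b^{-1}\sigma_a$ lies in $\Sigma$ for all colours $a,b,g$. Indeed, if $\rho$ is not the identity, then it agrees with some $\sigma_h$ at a vertex, and Claim 3 gives $\rho=\sigma_h$.

Next, let $a\ne b$ and fix a vertex $x$. As $\sigma_a^{-1}\sigma_bx\ne x$, there is a colour $g$ with $\sigma_g\sigma_a^{-1}\sigma_bx=x$. This member of $\Sigma$ has a fixed point, so it is the identity. Hence $\sigma_b^{-1}\sigma_a=\sigma_g\in\Sigma$.

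Together, these facts show that $\Sigma\sigma_b^{-1}\sigma_a=\Sigma$ for all $a,b$. The permutations $\tau$ with $\Sigma\tau=\Sigma$ therefore form a group of order at least $n-1$, contained in $\Sigma$. As $\Sigma$ is a union of its cosets, its order divides $n$. So this group is $\Sigma$.

Fix a vertex $o$. Identify each $\sigma\in\Sigma$ with the vertex $\sigma o$, and each colour $a$ with $\sigma_a$. Then $c(xy)=yx^{-1}$, and it remains to show that $\Sigma$ is abelian.

Suppose it is not, and choose $a_1,a_2,a_3\in\Sigma$ independently and uniformly. The tails $1,a_2^{-1}a_1$ and heads $a_1,a_3a_2^{-1}a_1$ likely form a rainbow quadrangle. Its matchings have the colour sets $\{a_1,a_3\}$ and $\{a_2,a_3a_2^{-1}a_1\}$. The same holds with $a_1$ and $a_3$ exchanged.

Now $a_3a_2^{-1}a_1\ne a_1a_2^{-1}a_3$ exactly when $a_2^{-1}a_1$ and $a_2^{-1}a_3$ do not commute. This has probability at least $1/4$, because the centre and the centraliser of each non-central element are proper subgroups. Fix an outcome in which these two colours differ and both quadrangles are rainbow. Right translation preserves colours, and all but at most $16$ right translations move the second quadrangle off the first. This gives a colour switcher, a contradiction. $\square$

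### 6.2 Proofs of the main theorems

*Proof of Theorems 1.1 and 1.2.* Let $G$ be a properly coloured $K_n$. We have seen that a Maamoun–Meyniel colouring has no rainbow Hamilton path.

Suppose first that $G$ has $n-1$ colours. If it has a colour switcher, Lemma 6.1 gives both the path and the cycle. Otherwise, by Lemma 6.2, $c(xy)=y-x$ in some abelian group. Since $c(xy)=c(yx)$, every element is its own inverse, so this is a Maamoun–Meyniel colouring. Identify its vertex set with the field $\mathbb F_n$, and let $\theta$ generate $\mathbb F_n^\times$. The cycle $1,\theta,\dots,\theta^{n-2}$ has length $n-1$, and its colours $(1+\theta)\theta^i$ are distinct.

Now suppose that $G$ has at least $n$ colours, in which case the path is already given by [6]. We may assume that $G$ has no rainbow Hamilton cycle. Apply Lemma 2.4 with $K+1$ in place of $K$, and contract $(\{x,y\},x,y,\emptyset)$ in $H$. This gives an $(n,\log^{-K}n)$-typical digraph with $N=|V(H)|-1$ vertices and at least $N$ colours.

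By Theorem 5.1(a), this digraph has a rainbow Hamilton path. By Theorem 5.1(b), it has a rainbow Hamilton cycle after three vertices other than the contracted one are deleted. Substituting $P$ for the contracted vertex gives a rainbow Hamilton path and a rainbow cycle of length $n-3$ in $G$. $\square$

*Proof of Theorem 1.3.* Suppose first that the loops do not all have the same colour. Then every colour appears on an edge which is not a loop. Call a colour *heavy* if it appears on at least $\sqrt n$ loops, and let $r\le\sqrt n$ be the number of heavy colours. Deleting the loops and the heavy colours leaves an $(n,2n^{-1/2})$-typical digraph $D$ with $n-r$ colours. If $r=0$, Theorem 5.1(a) applies directly.

If $r\ge1$, note that at most one colour has fewer than $n/2$ non-loop edges. Treating that colour first if it exists, greedily choose a matching $M$ with one non-loop edge of each heavy colour. Apply Lemma 2.5 in $D$ to the tails and heads of $M$, and contract $(U,u,v,C_U)$. The result has $N=n-|U|+1$ vertices and
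$$(n-r)-(|U|-r-1)=N$$
colours. Take a rainbow Hamilton path from Theorem 5.1(a), and replace the contracted vertex by the path on $U$ through $M$. This gives the required path.

Now suppose that all the loops have the same colour, so that the other edges use $n-1$ colours. By Lemmas 6.1 and 6.2, either there is a rainbow Hamilton path or we have the difference colouring of an abelian group $A$.

If the elements of $A$ do not sum to zero, then its Sylow 2-subgroup is nontrivial and cyclic. Gordon [7] proved that the elements of such a group can be ordered with distinct consecutive differences, which gives a rainbow Hamilton path. If they do sum to zero, there is no such path, since its colours would sum both to zero and to the difference of its ends. $\square$

*Proof of Corollary 1.4.* By Theorem 1.3, we need only consider the difference colouring of an abelian group whose elements sum to zero. Its Sylow 2-subgroup is then trivial or non-cyclic. Alspach, Kreher and Pastine [3] proved that the nonzero elements of such a group can be ordered cyclically with distinct consecutive differences. This is a rainbow directed cycle with $n-1$ edges. $\square$

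## References

[1] S. Akbari, O. Etesami, H. Mahini and M. Mahmoody. On rainbow cycles in edge colored complete graphs. *Australas. J. Combin.* 37, 2007.

[2] N. Alon, A. Pokrovskiy and B. Sudakov. Random subgraphs of properly edge-coloured complete graphs and long rainbow cycles. *Israel J. Math.* 222, 2017.

[3] B. Alspach, D. L. Kreher and A. Pastine. The Friedlander–Gordon–Miller conjecture is true. *Australas. J. Combin.* 67, 2017.

[4] L. D. Andersen. Hamilton circuits with many colours in properly edge-coloured complete graphs. *Math. Scand.* 64, 1989.

[5] J. Balogh and T. Molla. Long rainbow cycles and Hamiltonian cycles using many colors in properly edge-colored complete graphs. *European J. Combin.* 79, 2019.

[6] C. Bowtell, R. Montgomery, A. Müyesser and A. Pokrovskiy. A proof of Andersen's rainbow path conjecture for large $n$. arXiv:2608.06369, 2026.

[7] B. Gordon. Sequences in groups with distinct partial products. *Pacific J. Math.* 11, 1961.

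[8] S. Gould and T. Kelly. Hamilton transversals in random Latin squares. *Random Structures Algorithms* 62, 2023.

[9] S. Gould, T. Kelly, D. Kühn and D. Osthus. Almost all optimally coloured complete graphs contain a rainbow Hamilton path. *J. Combin. Theory Ser. B* 156, 2022.

[10] A. Gyárfás and G. N. Sárközy. Rainbow matchings and cycle-free partial transversals of Latin squares. *Discrete Math.* 327, 2014.

[11] G. Hahn. Un jeu de coloration. *Actes du Colloque de Cerisy*, 1980.

[12] O. Janzer. Rainbow Turán number of even cycles, repeated patterns and blow-ups of cycles. *Israel J. Math.* 253, 2023.

[13] M. Maamoun and H. Meyniel. On a problem of G. Hahn about coloured Hamiltonian paths in $K_{2^t}$. *Discrete Math.* 51, 1984.

[14] R. Montgomery. A proof of the Ryser–Brualdi–Stein conjecture for large even $n$. arXiv:2310.19779, 2023.

[15] R. Montgomery, A. Pokrovskiy and B. Sudakov. Decompositions into spanning rainbow structures. *Proc. London Math. Soc.* 119, 2019.

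[16] A. Müyesser and A. Pokrovskiy. A random Hall–Paige conjecture. arXiv:2204.09666, 2022.
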